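\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{oss}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Het}{\mathbb H}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\Sc}{\mathcal S}
\newcommand{\bq}{\mathbf q}
\newcommand{\ba}{\mathbf a}
\newcommand{\bG}{\mathbf G}
\newcommand{\fh}{\mathfrak h}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\avg}{avg}

\begin{document}
\title{\textbf{Stable prescribed-mean-curvature phase transitions: sheeting and curvature estimates in all dimensions}}
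\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove estimates, uniform in the parameter $\e$, for stable solutions with bounded energy of the inhomogeneous Allen--Cahn equation. The ambient Riemannian manifold has any dimension $n+1\ge3$, and the function $g$ prescribing the mean curvature is any Lipschitz function.

The first result is a sheeting theorem. A transition region that is close to a hyperplane, with any multiplicity, lies within distance $O(\e)$ of finitely many ordered graphs of small slope, whose mean curvature equals $g$ up to an error $O(\e)$ in $L^1$. The second result bounds the curvature of the transition layers in $L^p$. For $g=0$ the bound holds in every dimension for all $p<7$, which is optimal, and near hyperplanes for all $p<10$. For general $g$ it holds in every dimension for all $p<6$, and near hyperplanes for all finite $p$ if $n\le9$.
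\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{BW1} Bellettini and Wickramasekera developed a regularity and compactness theory for stable codimension $1$ varifolds with mean curvature prescribed by an ambient function $g$. It extends the theory of Schoen--Simon \cite{SS} and Wickramasekera \cite{Wic}. Like those works it rests on a sheeting theorem: close to a hyperplane, a stable varifold splits into ordered graphs. One of its purposes was the study of the inhomogeneous Allen--Cahn equation, carried out for $g>0$ in \cite{BW2}, following \cite{HT,TW} for $g=0$. These works regularise the varifold obtained in the limit $\e\to0$. They do not control the shape of the transition layers for $\e>0$, where the curvature bound they use is Tonegawa's $L^2$ estimate \cite{Ton}.

For $g=0$ and in low dimensions the layers are now well understood. Wang--Wei \cite{WW} and Chodosh--Mantoulidis \cite{CM} reduced pointwise curvature estimates to the classification of stable entire solutions. This classification was obtained in $\R^4$ under an energy bound in \cite{FS}, in $\R^3$ without one in \cite{CFFFS,LLW1}, and in $\R^7$ in \cite{OAI}. Liu, Luo, Wang, Wei, Wei and Wu \cite{LLW2} proved a sheeting property and rigidity for stable solutions, with applications to multiplicity one. In high dimensions pointwise estimates are false, for two different reasons. Singular minimal cones appear in $\R^8$ \cite{PW}. From $\R^{11}$ onwards, two nearly parallel layers can also interact strongly while remaining stable \cite{ADW,WW}; this has no analogue for varifolds.

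In the present paper we prove a sheeting theorem and curvature estimates for the layers which hold in every dimension and for every Lipschitz $g$, with no condition on the sign or the zero set of $g$. They measure the size of both obstructions. For $g=0$ the outcome is that stable phase transitions have the same curvature integrability, $p<7$, as area minimizing hypersurfaces \cite{CN}. We claim no novelty in the case $g=0$, $n\le 9$ of Theorem~\ref{thm:sheet} or the case $g=0$, $n\le6$ of Theorem~\ref{thm:main}.

\subsection{Stable solutions and other definitions}

Let $N$ be a Riemannian manifold of dimension $n+1\ge3$. Let $W(t)=\frac14(1-t^2)^2$, $\sigma=\sqrt2/3$ and $0<\e<1$. We consider solutions, always with $|u|\le2$, of
\begin{equation}\label{AC}
\e\Delta u-\e^{-1}W'(u)=-\sigma g .
\end{equation}
The \emph{energy} of $u$ is $\int\frac\e2|\nabla u|^2+\e^{-1}W(u)$. The \emph{Morse index} of $u$ is that of the form $\int\e^2|\nabla\phi|^2+W''(u)\phi^2$ on $C^1_c$, and $u$ is \emph{stable} if the index is zero.

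\begin{df}[\textit{Curvature of the layers}]
On $\{|u|<1\}$ put $\zeta=\sqrt2\,\e\operatorname{artanh}u$ and
\[\A_u=|\nabla^2\zeta|+\e^{-1}\big|1-|\nabla\zeta|^2\big| .\]
\end{df}

This vanishes for the planar heteroclinic solution. Where $\e\A_u\le\frac12$, the level sets of $u$ are regular and their second fundamental form is at most $2\A_u$.

\begin{df}[\textit{The class $\Sc(\tau,\Lambda)$}]
We write $u\in\Sc(\tau,\Lambda)$ if $u$ is a stable solution of \eqref{AC} with energy at most $\Lambda$ on the ball $B_4\subset\R^{n+1}$, for a smooth metric $h$, and
\[\e+\|h-h_{\rm eucl}\|_{C^4}+\|g\|_{C^{0,1}}\le\tau .\]
Points of $\R^{n+1}$ are written $x=(x',y)$ with $x'\in\R^n$.
\end{df}

\subsection{Regularity and compactness}

\begin{thm}[\textbf{curvature estimate}]\label{thm:main}
Let $2\le p<\infty$, and assume one of the following:
\begin{enumerate}
\item[(a)] $n\le6$;
\item[(b)] $p<7$, and either $g=0$ or $n\le9$;
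\item[(c)] $p<6$.
\end{enumerate}
Let $u$ be a stable solution of \eqref{AC} on $N$ with energy and $\|g\|_{C^{0,1}}$ at most $\Lambda$. Then for each compact $E\subset N$,
\[\frac1\e\int_{E\cap\{|u|\le0.9\}}\A_u^p\le C(N,E,p,\Lambda).\]
\end{thm}

\begin{thm}[\textbf{sheeting}]\label{thm:sheet}
Let $\Lambda,\delta>0$ and $2\le p<\infty$, and assume one of the following:
\begin{enumerate}
\item[(a)] $n\le9$;
\item[(b)] $g=0$ and $p<10$;
\item[(c)] $p<6$.
\end{enumerate}
There are $\tau,C>0$, depending only on $n,\Lambda,\delta,p$, with the following property. Suppose that $u\in\Sc(\tau,\Lambda)$ and
\begin{equation}\label{flat}
\{|u|\le0.9\}\subset\{|y|\le\tau\}.
\end{equation}
Then there are an integer $0\le m\le C$, functions $f_1\le\dots\le f_m$ in $C^2(B^n_1)$ and a closed set $\K\subset B_1^n$ such that, in $B_1^n\times(-1,1)$:
\begin{enumerate}
\item[(i)] $|Df_j|\le\delta$, and the union of the graphs is within Hausdorff distance $C\e$ of $\{|u|\le0.9\}$;
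\item[(ii)] $\Hc^n(\K)\le C\e^p$, and $\K=\emptyset$ if $n\le9$; over each $x'\notin\K$ the function $u$ has exactly $m$ zeros, which lie within $C\e^2$ of the points $(x',f_j(x'))$ and equal them if $g=0$;
\item[(iii)] there are unit normals $\nu_j$ to the graphs, pointing alternately up and down, for which the mean curvature vectors $H_j\nu_j$ satisfy $\int|H_j-g|\le C\e$;
\item[(iv)] $\int|D^2f_j|^p+\e^{-1}\int_{\{|u|\le0.9\}}\A_u^p\le C$.
\end{enumerate}
\end{thm}

\begin{thm}[\textbf{compactness}]\label{thm:comp}
Let $g$ be locally Lipschitz on $N$. Let $u_k$ solve \eqref{AC} with $\e_k\to0$, with energy and Morse index locally bounded independently of $k$. After passing to a subsequence, let $V$ be the limit varifold. There is a closed set $\Sigma\subset\spt\|V\|$, discrete if $n\le6$ and of Hausdorff dimension at most $n-7$ otherwise, such that near each point of $\spt\|V\|\setminus\Sigma$:
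\begin{enumerate}
\item[(i)] for $p$ as in Theorem~\ref{thm:sheet}, that theorem applies to $u_k$ for large $k$ after a change of scale; the sheets subconverge weakly in $W^{2,p}$ to ordered $C^2$ graphs with mean curvature $g\nu_j$, and the sum of these graphs is $V$;
\item[(ii)] if $n\le9$, the nodal sets $\{u_k=0\}$ are themselves unions of graphs, which converge in $C^{1,\alpha}$ for every $\alpha<1$.
\end{enumerate}
\end{thm}

\subsection{Remarks on the regularity theorems}

\begin{oss}[\textit{Optimality}]
The blow-downs of the stable solutions of \cite{PW} converge to a singular minimal cone in $\R^8$. They show, after taking products, that Theorem~\ref{thm:main} fails for $p=7$ whenever $n\ge7$. Any stable solution in $\R^{11}$ that has a planar blow-down and is not one-dimensional makes Theorem~\ref{thm:sheet}(iv) fail for $p>10$; see \cite{ADW} and the introduction of \cite{WW} for such two-layer solutions. The exponent $6$ arises because, for $g\ne0$, two layers can come into near contact at scale $\sqrt\e$. We do not prove that it is optimal.
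\end{oss}

\begin{oss}[\textit{The exceptional set}]
Wang and Wei \cite{WW} suggested that, for graphical layers in high dimensions, second order estimates should hold off a closed set of codimension $10$ in the interface. Theorem~\ref{thm:sheet}(ii),(iv) is an integral form of this, with no graphical hypothesis. We do not prove the statement about a fixed closed set.
\end{oss}

\begin{oss}[\textit{The method and its sources}]
We work with a distance-like function $z$, as in \cite{Ilm}. Testing stability with $1-u^2$ controls the discrepancy; compare the estimate of Villegas recalled in \cite{FS}. This shows that the layers have mean curvature $g+O(\e)$ in $L^1$. An adaptation of \cite{TW}, together with \cite{Wic}, makes them flat at each scale above $\e$. An induction on scales then prevents the approximating planes from rotating, and produces the sheets.

The interaction of the sheets is modelled on the Toda system of \cite{WW}, but we cannot derive that system, since the layers need not be smooth. Instead we prove directly that the mean curvatures of two adjacent sheets satisfy a Hardy inequality with the sharp constant. This uses the tangential stability inequality of \cite{FS}. We then apply Farina's exponential test functions \cite{Far} to the Newtonian potential of these mean curvatures, one scale at a time.
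\end{oss}

\section{Preliminaries}

Let $u\in\Sc(\tau,\Lambda)$ with $\tau$ small. Constants depend on $n$, $\Lambda$ and any parameters indicated. All estimates are interior. Each of the finitely many steps costs a small fixed part of the radius of the domain, which we do not record. The symbol $\avg$ denotes a mean value.

Put $F(t)=(1-t^2)/\sqrt2$ and $\Het(t)=\tanh(t/\sqrt2)$. Then $FF'=W'$, $F''=-\sqrt2$, $\Het'=F(\Het)$ and $\int_\R\Het'^2=2\sigma$.

\begin{lem}[normalisation]
There is a function $v$, a constant multiple of $u$ if $g=0$, such that $\e^i|\nabla^i(u-v)|\le C\tau\e$ for $i=0,1,2$, $F(v)\ge\tau\e^2$, and
\begin{equation}\label{veq}
\e^2\Delta v=W'(v)-\e gF(v)+\e^2R,\qquad W''(u)=W''(v)-\e gF'(v)+O(\tau\e^2),
\end{equation}
where $|R|+\e|\nabla R|\le C\tau$.
\end{lem}

\begin{proof}
Let $g_\e$ be the mollification of $g$ at scale $\e$. Put $b=\frac12\sigma\e g_\e$ and $\tilde v=u-b$. We have
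\[W'(\tilde v+b)-2b=W'(\tilde v)-\e g_\e F(\tilde v)+3\tilde vb^2+b^3,\]
so \eqref{veq} holds for $\tilde v$. Where $|\tilde v|>1$ it gives $\e^2\Delta|\tilde v|\ge|\tilde v|-1-C\tau\e^2$. By the maximum principle, $|\tilde v|\le1+C\tau\e^2$ in the interior. Take $v=\tilde v/(1+C_1\tau\e^2)$ with $C_1$ large.
\end{proof}

From now on $F$ and $F'$ stand for $F(v)$ and $F'(v)$. Define
\[v=\Het(z/\e),\qquad Y=\nabla z,\qquad w=1-|Y|^2,\qquad P=\sqrt2\,\e^{-2}Fw,\]
\[q=|w|+\e|\nabla w|+\e^2|\nabla Y|^2+\tau\e^2,\qquad I=\{|z|\le3\e\}.\]
The positive functions $1\pm v$ satisfy $\e^2|\Delta(1\pm v)|\le C(1\pm v)$. The Harnack inequality and the gradient estimate give $|Y|\le C$, and then \eqref{zeq} below gives $\e|\nabla Y|+q\le C$. We also have $\{|z|\le2\e\}\subset\{|u|\le0.9\}\subset I$ and
\begin{equation}\label{Abound}
\A_u\le C(|\nabla Y|+|w|/\e+\tau)\quad\text{on }\{|u|\le0.9\}.
\end{equation}

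\section{Local consequences of stationarity}

Equation \eqref{veq} and the Bochner formula give
\begin{align}
\Delta z&=\e^{-1}F'w-g+\e R/F,\label{zeq}\\
\dv(F^2\nabla Y)&=-F^2PY+O(\tau F),\label{Yeq}\\
\tfrac12\dv(F^2\nabla w)&=F^2\big(P|Y|^2-|\nabla Y|^2\big)+O(\tau F),\label{weq}\\
\e^2\Delta F&=(W''(u)+\e^2P)F+O(\tau\e^2).\label{Feq}
\end{align}
In particular $\e^2\Delta F\le(2+C\tau\e)F+C\tau\e^2$. On $\{|z|\ge2\e\}$ we have $\e^2\Delta(1-|v|)\ge1-|v|-C\tau\e^2$. Comparison with radial exponentials gives, for $\eta>0$ and $\tau$ small depending on $\eta$,
\begin{equation}\label{decay}
c_\eta e^{-(\sqrt2+\eta)\dist(x,I)/\e}-C\e^2\le F(x)\le Ce^{-c\dist(x,\{|z|\le2\e\})/\e}+C\tau\e^2 .
\end{equation}

\begin{lem}[estimates at scale $\e$]\label{lem:point}
Let $|z(x)|\le L\e$, and let $\Omega$ be the infimum of $\avg_{B_{2\e}(x)}|Y-e|^2$ over constant vectors $e$. Then on $B_\e(x)$,
\[\e|\nabla Y|\le C_L\Big(\Omega^{1/2}+\sup_{B_{2\e}(x)}|w|+\tau\e\Big),\qquad q\le C_L\big(\Omega+\avg_{B_{2\e}(x)}|w|+\tau\e^2\big).\]
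\end{lem}

\begin{proof}
Dilate by $1/\e$. Then $F\ge c_L$ on the ball, and \eqref{Yeq} is a uniformly elliptic linear equation for $Y-e$ with right side $O(|w|+\tau\e)$. This gives the first bound.

Let $a$ be the bracket in the second bound. Suppose that $\|w\|_{L^s}\le Ca$, as is true for $s=1$. Since $w$ is bounded, $\|w\|_{L^{2s}}^2\le Ca$. Hence $\|Y-e\|^2_{W^{2,2s}}\le Ca$ on a smaller ball. By Sobolev embedding, $|\nabla Y|^2$ has norm at most $Ca$ in $L^{s'}$, where $1/s'$ is smaller than $1/s$ by a fixed amount. Then \eqref{weq} gives $\|w\|_{W^{2,s'}}\le Ca$. Finitely many repetitions prove the bound.
\end{proof}

By the Poincar\'e inequality, $\Omega\le C\e^2\avg(|\nabla Y|^2+\tau^2)$.

Let $M^t=\{z=t\e,\ |Y|>\frac12\}$. It is a $C^2$ hypersurface with unit normal $\nu=Y/|Y|$ and mean curvature $H=-\dv\nu$. Since $\dv\nu=|Y|^{-1}\Delta z+\frac12|Y|^{-2}\partial_\nu w$ and $F'(0)=0$, equation \eqref{zeq} gives
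\begin{equation}\label{Heq}
|H-g|\le C_tq/\e\ \text{ on }M^t,\qquad g-H=\tfrac12\partial_\nu w+O(q^2/\e+\tau\e)\ \text{ on }M^0 .
\end{equation}

\section{Local consequences of stability}

\subsection{Integral estimates}

\begin{lem}
For Lipschitz $\phi$ with compact support, let $\mathcal R=C\tau\int F\phi^2+\int F^2|\phi||\nabla\phi||\nabla w|$. Then
\begin{align}
\int F^2P\phi^2&\le\int F^2|\nabla\phi|^2+C\tau\int F\phi^2,\label{S}\\
\int F^2|\nabla Y|^2\phi^2&\le\int F^2|\nabla\phi|^2+\mathcal R,\qquad \int F^2P_-\phi^2\le\mathcal R,\label{S2}\\
\int F^2(|\nabla Y|^2+|P|)\phi^2&\le C\int F^2|\nabla\phi|^2+C\tau\int F\phi^2.\label{S3}
\end{align}
\end{lem}

\begin{proof}
Testing stability with $F\phi$ and using \eqref{Feq} gives \eqref{S}. Multiply \eqref{weq} by $\phi^2$, and use $P|Y|^2=P-Pw\le P$ and \eqref{S}. This gives the first part of \eqref{S2}. For the second part, multiply \eqref{weq} by $\phi^2\beta(w)$, where $\beta$ is a non-increasing approximation of $1_{\{w<0\}}$. The term containing $\beta'$ has a favourable sign, and $|Y|>1$ where $w<0$. Finally $|\nabla w|\le C|\nabla Y|$, so \eqref{S3} follows by the Cauchy--Schwarz inequality.
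\end{proof}

\begin{lem}[density bounds]\label{lem:dens}
Let $\tau\le\tau_0(n)$ and $r\ge\e$. Then $\int_{B_r(x)}F\le C\e r^n$. If $x\in I$ then also $\int_{B_r(x)}F^2\ge c\,\e r^n$.
\end{lem}

\begin{proof}
Let $\mathsf e=F^2(1+|Y|^2)/2\e$ and $T=\mathsf eh-\e^{-1}F^2Y\otimes Y$. By \eqref{zeq},
\[|\dv T|\le C\tau F/\e,\qquad \operatorname{tr}T=n\mathsf e+F^2w/2\e,\qquad T\le\mathsf eh .\]
Let $\varrho$ be the distance from $x$. Let $\chi$ be non-increasing, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Put $\Theta(r)=r^{-n}\int\chi(\varrho/r)\mathsf e$ and $a(r)=\e^{-1}r^{-n}\int_{B_r}F$. By \eqref{S3} and Cauchy--Schwarz, $\e^{-1}\int_{B_r}F^2|w|\le C\e r^{n-1}a(2r)$. Testing $\dv T$ with $\chi(\varrho/r)\varrho\nabla\varrho$ therefore gives
\[r\Theta'(r)\ge-C(\e/r+r)\,a(2r).\]
By \eqref{decay}, and since $F\ge c$ within distance $\e$ of $I$,
\[a(r)\le C\e^{-1}r^{-n}\int_{B_{2r}}F^2+C\e+C(\e/r)^{n+1}.\]
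Integrate the differential inequality and absorb. For $K$ large and $r$ small, both depending only on $n$, we get
\[\sup_{K\e\le s\le r}\Theta(s)\le Cr^{-n}\int_{B_r}\mathsf e+C\e+CK^{-n-1}.\]
Taking $r$ fixed gives the upper bound. If $x\in I$ then $\Theta(K\e)\ge cK^{-n}$. Fixing $K$ large gives the lower bound.
\end{proof}

Let $q_L(x)=\sup_{B_{L\e}(x)}q$. Since $\e|\nabla Y|\le C$, the area of $M^t$ in a ball of radius $\e$ is at most $C\e^n$. So Lemmas~\ref{lem:point} and \ref{lem:dens} and \eqref{S3} give, for $r\ge\e$ and $|t|\le L$,
\begin{equation}\label{morrey}
\frac1\e\int_{B_r\cap\{|z|\le L\e\}}q_L+\int_{M^t\cap B_r}q_L\le C_L\e^2r^{n-2},\qquad \Hc^n(M^t\cap B_r)\le C_Lr^n .
\end{equation}
Since $F\le Ce^{-L}$ on $\{|z|>L\e\}$, we also have
\begin{equation}\label{tail}
\int_{B_r\cap\{|z|>L\e\}}F^2\le Ce^{-L}\e r^n,\qquad \frac1r\int_{B_r}F^2|\nabla w|\le\Big(C_L\frac\e r+Ce^{-L/2}\Big)\e r^{n-2}.
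\end{equation}

\subsection{Limits at intermediate scales}

We use the following theorem of Wickramasekera \cite{Wic}. Let $V$ be a stationary integral $n$-varifold in an open subset of $\R^{n+1}$. Assume that its regular part satisfies the stability inequality, and that no tangent cone consists of three or more half-hyperplanes with a common boundary. Then $\operatorname{sing}V$ has dimension at most $n-7$, and is empty if $n\le6$. Moreover, if $V$ has mass at most $\Lambda$ in $B_2$ and its support there is sufficiently close to a hyperplane, then near the centre $V$ is a sum of smooth graphs with curvature at most $C(n,\Lambda)$.

An \emph{admissible sequence} is obtained from $u_k\in\Sc(\tau_k,\Lambda)$, $\tau_k\to0$, by translating and dilating balls $B_{r_k}(x_k)$ with $\e_k/r_k\to0$ to unit size. We dilate $z_k$ as a length and rename $\e_k/r_k$ as $\e$. The estimates above are preserved.

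\begin{Prop}\label{prop:limit}
Along a subsequence of an admissible sequence, the varifolds $|M^t|$ converge for every $t$ to the same varifold $V$, and $I\to\spt\|V\|$ locally in Hausdorff distance. For continuous $\psi(x,Y)$, even in $Y$ and compactly supported in $x$,
\begin{equation}\label{diffuse}
\frac1{2\sigma\e}\int F^2\psi(x,Y)\to\int\psi(x,\nu_V)\,d\|V\| ,
\end{equation}
where $\nu_V$ is a unit normal to $V$. The varifold $V$ satisfies the hypotheses of Wickramasekera's theorem.
\end{Prop}

\begin{proof}
\emph{Convergence.} Let $\psi$ be $C^1$ and supported in $\{|Y|>\frac12\}$. Apply the divergence theorem to $\psi(x,Y)Y$ between two levels of $z$. By \eqref{morrey}, the integrals $\int_{M^t}\psi|Y|$ for $|t|\le L$ differ by $O(\e)$. Also $|Y|\to1$ in measure. So the limit $V$ does not depend on $t$, and the coarea formula and \eqref{tail} give \eqref{diffuse}. Lemma~\ref{lem:dens} and \eqref{decay} give the Hausdorff convergence.

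The tensor $T$ converges to $2\sigma\|V\|$ times the tangential projection, and $\dv T\to0$. So $V$ is stationary. By \eqref{morrey} and the coarea formula, there is $s\in(\frac12,\frac34)$ such that $M^0\cap\{|Y|>s\}$ has boundary measure $O(\e)$. Its curvature is bounded in $L^2$. So $V$ is integral, by Allard's compactness theorem \cite{All}.

\emph{Stability.} Near a regular point extend $\nu_V$ smoothly. Let $\chi(x,Y)$ be a cutoff equal to $1$ for $Y$ near $\nu_V$ and to $0$ for $|Y-\nu_V|>\frac13$. Apply the divergence theorem on $M^t$ to $\phi\chi\,(Y-\nu_V)$. The factor $Y-\nu_V$ tends to $0$ in $L^2$ on the support of $\chi$, while $\nabla Y$ is bounded in $L^2$. Hence $\int_{M^t}\phi\chi\,\nabla^{M^t}(Y-\nu_V)\to0$. The same holds with $-\nu_V$. It follows that
\[\int|A_V|^2\phi^2\,d\|V\|\le\liminf\int_{M^t}|\nabla Y|^2\phi^2\]
for $\phi$ supported off $\operatorname{sing}V$. Integrate in $t$ against $\Het'(t)^2$, and use Fatou's lemma, \eqref{S2}, \eqref{tail} and \eqref{diffuse}. We get $\int|A_V|^2\phi^2d\|V\|\le\int|\nabla\phi|^2d\|V\|$. Choosing $\phi$ constant along normals gives the stability inequality.

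\emph{Tangent cones.} Tangent cones of $V$ are again limits of admissible sequences. So it suffices to exclude $V=C_0\times\R^{n-1}$, where $C_0\subset\R^2$ is a finite union of rays containing two non-collinear rays $\ell_1,\ell_2$. Let $J$ be the length of the $\R^2$-component of $Y$. For $a\in B_1^{n-1}$ let $\gamma_a=M^0\cap\{J>\frac12\}\cap(B^2_2\times\{a\})$. By the coarea formula, for all $a$ outside a set of small measure,
\[\int_{\gamma_a}(1+|\nabla Y|^2)\le C,\qquad\int_{\gamma_a}(1-J)^2\to0 .\]
Take a weight $\psi(x,Y)\ge0$ supported near the half-hyperplane $\ell_i\times\R^{n-1}$, away from its edge, and near its unit normals. Sum $\psi$ over the points of $M^0$ lying above a given point of this half-hyperplane. The resulting function is bounded in $W^{1,1}$ by \eqref{morrey}, so it converges in $L^1$. Thus for most $a$, the curve $\gamma_a$ has points converging to a point of $\ell_i\setminus\{0\}$, for both $i=1,2$.

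Fix such values $a=a_k$. On the arcs through these points $Y$ is uniformly $C^{1/2}$ in arclength. So $J\to1$ uniformly on them, and they have no endpoints in $B_2^2$. They converge in $C^1$ to regular curves in $C_0$, which must be the full lines through $\ell_1$ and $\ell_2$. Hence the arcs cross transversally for large $k$. This is impossible, because $\gamma_a$ is an embedded curve.
\end{proof}

\begin{df}[\textit{Flatness}]
The solution is \emph{$\eta$-flat at $(x,r)$ with normal $e$} if the following holds after dilating $B_r(x)$ to $B_1$. There is a sum $V_0$ of at most $m_0$ hyperplanes normal to $e$, repetitions allowed, such that in $B_{100}$ the varifold $|M^0|$ is within $\eta$ of $V_0$, in a fixed metric for varifold convergence, and $I$ is within distance $\eta$ of $\spt\|V_0\|$. Here $m_0=m_0(n,\Lambda)$ is the bound given by Lemma~\ref{lem:dens}.
\end{df}

From now until the proof of Theorem~\ref{thm:main} we assume \eqref{flat}.

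\begin{lem}\label{lem:reif}
Given $\eta>0$, there is $K$ such that, for $\tau$ small, the solution is $\eta$-flat at $(x,r)$ with some normal $e(x,r)$ whenever $x\in I$ and $r\ge K\e$.
\end{lem}

\begin{proof}
Fix a cutoff $\chi$ equal to $1$ on $[0,200]$, and put
\[\mathcal T(x,r)=\min_{|e|=1}\e^{-1}r^{-n}\int\chi(|\cdot-x|/r)\,F^2|Y\wedge e|^2 .\]
A stationary integral varifold with constant tangent plane is a sum of parallel hyperplanes. By Proposition~\ref{prop:limit} it therefore suffices to show that $\mathcal T(x_k,r_k)\to0$ whenever $\tau_k+\e_k/r_k\to0$. At fixed scales this follows from \eqref{flat}.

If the claim fails, fix a small $\eta_0>0$ and let $s_k\ge r_k$ be the largest scale with $\mathcal T(x_k,s_k)=\eta_0$. Then $s_k\to0$. The dilations by $s_k$ converge to a varifold $V$ in $\R^{n+1}$ whose tilt is at most $\eta_0$ at all scales $\ge1$, with equality at scale $1$. For $\eta_0$ small, each tangent cone of $V$ at infinity is close to a hyperplane. Wickramasekera's curvature bound, applied at large scales, shows that $V$ is a sum of parallel hyperplanes. This contradicts the equality.
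\end{proof}

\section{The sheets}

\subsection{The approximating planes do not rotate}

\begin{Prop}\label{prop:tilt}
Lemma~\ref{lem:reif} holds with $e(x,r)=e_{n+1}$.
\end{Prop}

\begin{proof}
Fix a small $\delta_0>0$. Apply Lemma~\ref{lem:reif} with a much smaller $\eta$, and put $\rho=K\e$. In this proof the constants $C$ may depend on $\delta_0$ but not on $\eta$ or $K$, and $o_\eta(1)\to0$ as $\eta\to0$. The direction $\pm e(x,r)$ changes by $o_\eta(1)$ between comparable scales and nearby points. It suffices to prove that
\begin{equation}\label{angle}
\angle\big(\pm e(x,s),\pm e(x,r)\big)\le\delta_0\quad\text{if }x\in I,\ \rho\le s\le r,\ B_{10^5r}(x)\subset B_3 .
\end{equation}
This is clear while $r/\rho$ is bounded, and we argue by induction on dyadic values of $r$. Assume \eqref{angle} for $r/2$, and rotate so that $e(x,r)=e_{n+1}$. Then $e(\tilde x,s)$ is within $2\delta_0$ of $\pm e_{n+1}$ for all $\tilde x\in I\cap B_{10r}(x)$ and $\rho\le s\le r$.

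\emph{Step 1: the tilted part is small.} Let $M=M^0$ and $\vartheta=\dist(Y,\{\pm e_{n+1}\})$. Let $\varphi(Y)$ be a Lipschitz function which vanishes if $\vartheta\le3\delta_0$ or $|Y|\le0.6$, and equals $1$ if $\vartheta\ge4\delta_0$ and $|Y|\ge0.7$. By flatness and \eqref{morrey}, its support meets $M$ in area $o_\eta(1)\rho^n$ in each ball of radius $\rho$. The Michael--Simon inequality \cite{MS} and H\"older's inequality give
\[\int_M\psi^2\le C\,\Hc^n(\spt\psi)^{2/n}\int_M|\nabla\psi|^2+(1+|\nabla Y|^2)\psi^2 .\]
Apply this to $\psi=\varphi\omega\chi_i$. Here $\omega$ is a cutoff for $B_s(x)$, $\rho\le s\le4r$, and $\sum\chi_i^2=1$ is a partition of unity at scale $\rho$. Summing and using \eqref{morrey},
\[\int_M\varphi^2\omega^2\le o_\eta(1)\Big(\rho^2s^{n-2}+\int_M\varphi^2\omega^2\Big).\]
So $M\cap B_s(x)\cap\{\vartheta>4\delta_0\}$ has area at most $C\rho^2s^{n-2}$. By Cauchy--Schwarz, the integral of $|DY|$ over it is at most $C\rho s^{n-2}$.

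Let $r_i=\theta^ir$ for $0\le i\le l$, where $\theta<\frac12$ is chosen below and $r_l\ge K_1\rho$ with $K_1$ large. By the coarea formula there is $k\in(4\delta_0,5\delta_0)$ such that, for $\Gamma=M\cap\{\vartheta=k\}$,
\[b_i:=r_i^{1-n}\Hc^{n-1}(\Gamma\cap B_{2r_i}(x))\quad\text{satisfies}\quad\sum b_i\le C\rho/r_l .\]
The hypersurface $M'=M\cap\{\vartheta<k\}$ is locally a graph of slope at most $6\delta_0$, and its boundary lies in $\Gamma$.

\emph{Step 2: following one sheet.} Let $D_i=B^n_{r_i}(x')$. By flatness, if $\delta_0m_0$ is small, there is an interval $J_i$ of heights, extending between $r_i/2$ and $r_i$ on each side of $x$, such that $I$ misses $D_i\times\partial J_i$. The number of points of $M'\cap(D_i\times J_i)$ above a point of $D_i$ is a $BV$ function with variation at most $b_ir_i^{n-1}$. By the isoperimetric inequality it equals a constant $m_i$ off a set of relative measure $Cb_i^{n/(n-1)}$. Flatness gives $m_i\ge1$.

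Let $\xi^i_j$ be the slope of $M'$ at the $j$-th lowest of these points, or $0$ if there is no such point. The number of points in $J_i$ below $J_{i+1}$ is likewise almost constant on $D_{i+1}$. So, starting from $j_l=1$, we can choose $j_i\le m_i$ such that the fields $\xi^i=\xi^i_{j_i}$ satisfy $\xi^i=\xi^{i+1}$ on $D_{i+1}$ off a set of relative measure $Cb_i^{n/(n-1)}$.

\emph{Step 3: decay.} The field $\xi=\xi^i$ is $C^1$ and locally a gradient off the projection of $\Gamma$. Let $\mathsf A(\xi)$ be the area integrand of the constant metric $h(x)$. The mean curvature of $M'$ in this metric is $O(\tau+q/\e+\tau r_i|\nabla Y|)$, by \eqref{Heq}. So by \eqref{morrey}, $\operatorname{curl}\xi$ and $\dv D\mathsf A(\xi)$ are measures on $D_i$ of mass at most $C\beta_ir_i^{n-1}$, where
\[\beta_i=b_i+\e/r_i+\tau r_i .\]
Fix $1<\gamma<n/(n-1)$. Let $\bar\xi^i$ be the mean of $\xi^i$ on $D_i$, and $\Phi_i=(\avg_{D_i}|\xi^i-\bar\xi^i|^\gamma)^{1/\gamma}$. On the range of $\xi$ we have $|D^2\mathsf A-\mathrm{Id}|\le C(n)\delta_0$. By the Calder\'on--Zygmund estimates for the div--curl system, $\xi$ differs from a harmonic field by at most $C(n)\delta_0\Phi_i+C\beta_i$ in $L^\gamma$ mean. Together with Step 2 this gives
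\[\Phi_{i+1}\le C(n)(\theta+\theta^{-n}\delta_0)\Phi_i+C\beta_i,\qquad|\bar\xi^{i+1}-\bar\xi^i|\le C(\Phi_i+\beta_i).\]
Choose $\theta$, and then $\delta_0$, so that the first coefficient is at most $\frac12$. By flatness, $\xi^i$ is within $o_\eta(1)+Cb_i$, in $L^\gamma$ mean, of the slope of the planes normal to $e(x,r_i)$. Summing over $i$,
\[\angle\big(\pm e(x,r_l),\pm e(x,r)\big)\le o_\eta(1)+C(\tau+1/K_1).\]
Choose $K_1$ large, and then $\eta$ and $\tau$ small. Any $s\in[\rho,r]$ is within a factor $K_1/\theta$ of $r$ or of some admissible $r_l$. This proves \eqref{angle}.
\end{proof}

\subsection{Construction of the sheets}

\begin{Prop}\label{prop:sheets}
Given $\delta>0$ there are $K\ge1/\delta$ and $\kappa,C>0$ such that the following holds for small $\tau$, with $\rho=K\e$. There are $m\le C(n,\Lambda)$, a closed set $\K$, and $C^2$ functions $f_1^t\le\dots\le f_m^t$ on $B^n_2$, for $|t|\le6$, with these properties. We write $f_j=f_j^0$.
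\begin{enumerate}
\item[(i)] $|Df^t_j|\le\delta$, and the graphs of the $f_j$ are within Hausdorff distance $C\e$ of $I$.
\item[(ii)] Over the complement of $\K$, the set $\{z=t\e\}$ consists of the $m$ disjoint graphs of the $f^t_j$. On them $Y/|Y|$ is a normal $\nu_j$ which points alternately up and down.
\item[(iii)] The function $\bq(x')=\sum_j\sup_{B_{200\rho}(x',f_j(x'))}q$ is at least $\kappa$ within distance $\rho$ of $\K$. The mean curvatures of the graphs satisfy $|H^t_j-g|\le C\bq/\e$ everywhere.
\end{enumerate}
\end{Prop}

\begin{proof}
We obtain slope $C(n,\Lambda)\delta$, which is enough. Apply Proposition~\ref{prop:tilt} with $\eta\ll\delta$ and $K\ge6/\delta$.

Let $a$ range over a cubical lattice in $\R^n$ of mesh $\rho/\sqrt n$. Call a height \emph{free at $a$} if it is at distance at least $\delta\rho$ from the height of every point of $I$ above $B^n_{10\rho}(a)$. By flatness, every interval of length $C\delta\rho$ contains a height that is free at $a$ and at any given lattice point within $6\rho$ of $a$.

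Let $y_1<y_2\le y_1+10\rho$ be free at $a$, and let $D\subset B^n_{10\rho}(a)$ be a disc of radius $\rho$. By flatness, $\Hc^n(M^0\cap(D\times(y_1,y_2)))/\Hc^n(D)$ is within $\frac1{10}$ of an integer independent of $D$. This integer is positive if the slab meets $I$ above $B^n_{9\rho}(a)$. These integers are additive. Adding them from below defines a non-decreasing function $N_a$ of the free height, and the functions of nearby lattice points agree at common free heights. So the final value $m$ of $N_a$ is independent of $a$, and it is bounded by the area bound. The numbers $c_j(a)=\inf\{y:N_a(y)\ge j\}$ vary by at most $C\delta\rho$ between nearby lattice points. They are, up to $C\delta\rho$, the heights of $I$ near $a$.

Call $a$ \emph{good} if $q\le\kappa$ on $B_{100\rho}(x)$ for every $x\in I$ above $B^n_{10\rho}(a)$. Let $\kappa$ be small depending on $K$. Then on each such ball $z$ is $C^1$-close to an affine function with unit gradient, and this gradient is almost vertical by flatness. So above $B^n_{3\rho}(a)$ the set $\{z=t\e\}$ consists of exactly $m$ graphs $f^t_{j,a}$ of slope at most $\delta$. Their orientations alternate, and $|f^t_{j,a}-c_j(a)|\le C\delta\rho$. If $a$ is not good, put $f^t_{j,a}=c_j(a)$.

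Define $f^t_j=\sum_a\chi_af^t_{j,a}$, where $\chi_a$ is a partition of unity at scale $\rho$ subordinate to the discs $B^n_{3\rho}(a)$. Let $\K$ be the union of the closures of these discs over the points $a$ that are not good. Then $|Df^t_j|\le C\delta$ and $|D^2f^t_j|\le C/\e$. The bound on $H_j^t$ follows from \eqref{Heq} off $\K$, and from $\bq\ge\kappa$ on $\K$.
\end{proof}

From now on, constants $C$ may depend on $\delta$. Since $F\le C\e^2$ for $|y|\ge\frac12$, cutting off test functions there causes negligible errors, which we omit. By (i) and \eqref{decay}, $\int F\,dy\le C\e$ on every vertical line. Define
\[\lambda(x')=1+\avg_{B^n_{300\rho}(x')}\ \frac1\e\int F^2(|\nabla Y|^2+|P|)\,dy .\]
Lemma~\ref{lem:point} and \eqref{S3}, applied to translates of $\phi(x')$, give
\begin{equation}\label{rough}
\bq\le C\e^2\lambda,\qquad\int\lambda\phi^2\le C\int|D\phi|^2\ \ \text{for }\phi\in C^1_c,\qquad\int_{B^n_r}\lambda\le Cr^{n-2}.
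\end{equation}

\section{Interaction between adjacent sheets}

Fix $1\le j<m$. Replacing $(u,g)$ by $(-u,-g)$ if necessary, we assume that $\nu_j$ and $\nu_{j+1}$ point into the gap between the two sheets. Define on $B_2^n$
\[G=G_j=e^{-\sqrt2(f_{j+1}-f_j)/\e},\qquad\fh=\frac{\sqrt2}\e\sum_{i=j,j+1}\sqrt{\det h}\,(g-H_i),\]
where each summand is evaluated on the corresponding sheet. Then $|\fh|\le C\bq/\e^2\le C\lambda$. Subtracting the mean curvature equations of the two graphs gives
\begin{equation}\label{gapeq}
\mathcal L\log G=-\fh+O(\sup|g|/\e),\qquad\mathcal L\psi=\dv(aD\psi+b\psi)+c\cdot D\psi+d\psi,
\end{equation}
where $|a-\mathrm{Id}|\le C(n)\delta$ and $|b|+|c|+|d|\le C\tau$.

\subsection{A sharp Hardy inequality}

In this subsection integrals are taken over a disc of radius $r$ or the cylinder above it. We write $o(1)$ for a quantity that tends to $0$ as $\tau+\e/r\to0$, with the other parameters fixed.

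\begin{lem}\label{lem:tang}
For fixed $L$ and $\kappa'>0$, the set $I\cap\{q_L>\kappa'\}$ is covered by $o((r/\e)^{n-2})$ balls of radius $\e$. Moreover
\begin{equation}\label{small}
\frac1\e\int_{\{|z|\le L\e\}}\big(|\nabla Y|^2+\e^{-2}q_L^2\big)+\int_{M^0}\big(|\nabla Y|^2+\e^{-2}q^2\big)+\frac1\e\int F^2P_-=o(r^{n-2}).
\end{equation}
\end{lem}

\begin{proof}
Let $e=\partial_y/|\partial_y|$, $X=Y-\langle Y,e\rangle e$ and $\mathcal N=|\nabla X|^2-|\nabla|X||^2\ge0$. Let $\phi(x')$ be a cutoff at scale $r$. Test \eqref{S} with $|X|\phi$ and \eqref{Yeq} with $X\phi^2$, and subtract. Since $|\nabla e|\le C\tau$,
\[\int F^2\mathcal N\phi^2\le\int F^2|X|^2|\nabla\phi|^2+C\tau\e r^{n-1}=o(\e r^{n-2}).\]
The last step uses Proposition~\ref{prop:tilt} and \eqref{diffuse}.

We claim that there are $L',c>0$ such that, for small $\tau$, each $x\in I$ with $q_L(x)>\kappa'$ satisfies $\int_{B_{L'\e}(x)}F^2\mathcal N\ge c\,\e^{n-1}$. Otherwise, dilating by $1/\e$, we obtain a stable entire solution of $\Delta v=W'(v)$ with $|v|<1$, $q\not\equiv0$ and $\mathcal N=0$. The direction of $X$ is locally constant where $X\ne0$. By analyticity, $v$ depends on at most two variables. A stable solution in $\R^2$ with $|v|<1$ is a planar heteroclinic \cite{GG,AC}, for which $q=0$. This proves the claim, and the covering statement follows.

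Since $\kappa'$ is arbitrary, the covering statement and \eqref{morrey} handle the terms in \eqref{small} containing $q$. Next, $\mathcal N$ controls $\nabla^2z$, up to $O(\tau)$, on the orthogonal complement of a $2$-plane containing $e$ and $Y$. On this $2$-plane, $\nabla^2z$ is then determined by $\nabla^2z(Y)=-\frac12\nabla w$ and by the trace $\Delta z$. Hence $|\nabla Y|^2\le C_L(\mathcal N+q^2/\e^2+\tau^2)$ a.e.\ on $\{|z|\le L\e\}$. This handles the first curvature term, and Lemma~\ref{lem:point} transfers the bound to $M^0$. The last term follows from \eqref{S2} and \eqref{tail}.
\end{proof}

In particular $\Hc^n(\K\cap B^n_r)=o(\e^2r^{n-2})$. By \eqref{Heq} and \eqref{morrey}, once $\tau+\e/r$ is small,
\begin{equation}\label{hmorrey}
\int_{B_r^n}|\fh|\le C_0r^{n-2},\qquad C_0=C_0(n,\Lambda)\text{ independent of }\delta .
\end{equation}

\begin{Prop}\label{prop:hardy}
For $\phi\in C^1_c(B^n_r)$,
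\[\int\fh\,\phi^2\le\int|D\phi|^2+o(1)\,r^n\sup|D\phi|^2 .\]
\end{Prop}

\begin{proof}
Normalise so that $\sup|D\phi|=1/r$, and fix a large $L$. We write $A\simeq B$ if $|A-B|\le(o(1)+C/L)\e r^{n-2}$, with $C$ independent of $L$. We define $\lesssim$ in the same way.

\emph{Step 1: removing the bad set.} Consider the points $x'\notin\K$ above which the following holds. The set $\{|z|\le L\e\}$ consists of $m$ disjoint layers around the sheets, and in the $i$-th layer $Y$ is within $1/L$ of the vertical unit vector nearest to $\nu_i$. By Proposition~\ref{prop:tilt} and Lemma~\ref{lem:tang}, the remaining points are covered by $o((r/\e)^{n-2})$ discs of radius $\e$. Multiply $\phi$ by a cutoff at scale $\e$ which vanishes on these discs. This changes $\int\fh\phi^2$ by $o(r^{n-2})$, and changes $D\phi$ by $o(r^{(n-2)/2})$ in $L^2$. So we may assume that the description holds above $\spt\phi$, while $|\phi|\le1$ and $\int|D\phi|^2\le Cr^{n-2}$. For $i=j,j+1$ put
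\[\mathsf h_i=\int_{\operatorname{graph}f_i}(g-H_i)\phi^2=O(\e r^{n-2}).\]

\emph{Step 2: the outer sides.} Let $\Omega_0$ be the gap between sheets $j$ and $j+1$. Let $\Omega_j$ be the region below sheet $j$, down to sheet $j-1$ if there is one. Let $\Omega_{j+1}$ be the corresponding region above sheet $j+1$. On $\Omega_i$, $i=j,j+1$, extend $\nu_i$ vertically to a unit field $e_i$, and put $\chi=\langle Y,e_i\rangle_+$. Then $\chi=|Y|$ on sheet $i$, and $\chi=0$ in the layer of the next sheet. By \eqref{small}, $\int F^2|\nabla e_i|^2\phi^2=o(\e r^{n-2})$.

Integrate \eqref{Yeq} against $\chi\phi^2e_i$ over $\Omega_i$. All terms containing $\nabla e_i$ are negligible, by Cauchy--Schwarz and \eqref{S3}. Since $F(0)^2=\frac12$, the boundary term is $-\frac14\int\partial_\nu w\,\phi^2$. With \eqref{Heq} we get
\begin{equation}\label{outer}
\int_{\Omega_i}F^2\big(|\nabla(\chi\phi)|^2-P\chi^2\phi^2\big)\simeq\int_{\Omega_i}F^2\chi^2|\nabla\phi|^2-\tfrac12\mathsf h_i\simeq\sigma\e\int|D\phi|^2-\tfrac12\mathsf h_i .
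\end{equation}

\emph{Step 3: the gap.} On $\Omega_0$ put $\chi=1+(1-z/\e)_+(|Y|-1)$. Extended by zero, $\chi\phi$ is then Lipschitz. Here $|\chi-1|+\e|\nabla\chi|\le Cq$, and both terms vanish for $z>\e$. So \eqref{small} gives
\begin{equation}\label{inner}
\int_{\Omega_0}F^2\big(|\nabla(\chi\phi)|^2-P\chi^2\phi^2\big)\simeq2\sigma\e\int|D\phi|^2-\int_{\Omega_0}F^2P\phi^2 .
\end{equation}
To estimate the last term, consider
\[Z=\frac{\nabla(F^2w)}{2F^2}=\tfrac12\nabla w+\e^{-1}F'wY .\]
By \eqref{weq} and \eqref{zeq}, in the layers $|Z|\le Cq/\e$ and $|\dv Z|\le C_L(|\nabla Y|^2+q^2/\e^2+\tau)$. Let $M_i^t$ be the level $\{z=t\e\}$ in the $i$-th layer. The divergence theorem for $\phi^2Z$, with \eqref{small} and \eqref{Heq}, gives
\[\int_{M_i^t}\langle Z,\nu\rangle\phi^2=\mathsf h_i+o(\e r^{n-2})\qquad(|t|\le L).\]
Put $\Xi_i(t)=\e^{-1}\int_{M_i^t}F^2w\,\phi^2$. The divergence theorem for $F^2w\phi^2\nu$ gives
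\[\Xi_i(t)-\Xi_i(t_0)=2\mathsf h_i\int_{t_0}^t\Het'^2+o(\e r^{n-2}).\]
By the bound on $P_-$ in \eqref{small}, we can choose $t_0\in[-L,1-L]$ with $\Xi_i(t_0)\ge-o(\e r^{n-2})$. The same bound allows us to discard the part of $\Omega_0$ where $z>L\e$. By the coarea formula,
\[\int_{\Omega_0}F^2P\phi^2\gtrsim\sum_i\int_0^L\sqrt2\,\Het'\,\Xi_i\,dt\gtrsim\sum_i2\sqrt2\,\mathsf h_i\int_0^\infty\Het'(t)\int_{-\infty}^t\Het'^2=\frac{13}6\sum_i\mathsf h_i .\]
Here the double integral equals $\int_0^1\big(\sigma+(s-s^3/3)/\sqrt2\big)ds=\sigma+\frac5{12\sqrt2}$.

Now apply \eqref{S} to $\chi\phi$ and use \eqref{outer} and \eqref{inner}. We obtain
\[\Big(\frac{13}6+\frac12\Big)(\mathsf h_j+\mathsf h_{j+1})\lesssim4\sigma\e\int|D\phi|^2 .\]
We have $\frac83=4\sqrt2\,\sigma$ and $\sqrt2(\mathsf h_j+\mathsf h_{j+1})\simeq\e\int\fh\phi^2$. Since $L$ is arbitrary, the proposition follows.
\end{proof}

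\subsection{Integrability of the interaction}

We now fix the order of the remaining constants. A small loss $\eta>0$ is chosen first, then $\delta\ll\eta$, and $\tau$ is chosen last. In exponents, $O(\eta)$ has a constant depending only on $n$, $\Lambda$ and $p$.

\begin{lem}\label{lem:gap}
We have $G^{1+\eta}\le C\e^2\lambda$.
\end{lem}

\begin{proof}
Near $\K$ this follows from $\bq\ge\kappa$. Elsewhere, $Y$ turns from nearly $e_{n+1}$ to nearly $-e_{n+1}$ along the vertical segment of length $\ell=f_{j+1}-f_j$ between the sheets. Hence $\int F^2|\nabla Y|^2dy\ge c\,\ell^{-1}\min F^2$, the minimum being over the segment. Each point of the segment is within $\ell/2$ of $I$. By \eqref{decay}, either $\min F^2\ge c\,e^{-(\sqrt2+\eta)(1+\tau)\ell/\e}$, or the right side of this inequality is at most $C\e^4$. In the first case the claim follows, because $G$ varies by a bounded factor on discs of radius $300\rho$. In the second case it follows from $\lambda\ge1$.
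\end{proof}

Let $r_0$ be a small fixed radius if $g=0$, and let $r_0=\sqrt\e$ otherwise. In both cases $r_0^2\sup|g|\le\e$. Put $\e_0=\e/r_0$.

Let $k\ge0$ be a smooth radial function of integral $1$ supported in $B^n_1$. Let $k_s$ be its dilation to scale $s$, with $k_0$ the Dirac mass. For $s<s'$ there is a radial function $\Gamma_{s,s'}$, supported in $B^n_{s'}$, with $-\Delta\Gamma_{s,s'}=k_s-k_{s'}$. It satisfies $|D\Gamma_{s,s'}|\le C(s+|x'|)^{1-n}$. Define
\[U_s=\Gamma_{s,r_0/100}*\fh,\qquad U=U_0 .\]

\begin{Prop}\label{prop:exp}
Let $0<\beta<4$, and let $B=B^n_{r_0}(x')$. On the concentric disc $\frac18B$,
\begin{equation}\label{GU}
G\le C\e_0^{2-O(\eta)}e^{U}.
\end{equation}
Moreover
\begin{equation}\label{Gbeta}
\int_{\frac18B}G^\beta\lambda\le C\e_0^{2\beta-O(\eta)}\int_B\lambda .
\end{equation}
\end{Prop}

\begin{proof}
Dilate so that $B=B_1^n$ and $\e=\e_0$. The functions $\fh$ and $\lambda$ scale like $r^{-2}$, so \eqref{rough}--\eqref{hmorrey} and Proposition~\ref{prop:hardy} are preserved. Let $K_2$ be large, so that \eqref{hmorrey} holds for $r\ge K_2\e$. Fix $1<\gamma<n/(n-1)$. The kernel bound, \eqref{hmorrey} and $|\fh|\le C\e^{-2}$ give, for $s\ge K_2\e$,
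\begin{equation}\label{DU}
|DU_s|+\big(\avg_{B^n_s}|DU|^\gamma\big)^{1/\gamma}\le C(n)C_0/s,\qquad|DU|\le C/\e .
\end{equation}

\emph{Step 1: proof of \eqref{GU}.} By \eqref{gapeq}, the function $\psi=\log G-U$ satisfies
\[\mathcal L\psi=-\dv\big((a-\mathrm{Id})DU+bU\big)-c\cdot DU-dU+O(1).\]
Write $\psi=\psi^0+\psi^1$ on $B^n_{1/2}$, where $\mathcal L\psi^0=0$ and $\psi^1$ vanishes on the boundary. Let $\gamma'$ be the exponent dual to $\gamma$. For small $\delta$, Meyers' estimate \cite{Mey} shows that the gradient of the Green function of $\mathcal L$ has $L^{\gamma'}$ mean at most $C(n)s^{1-n}$ on the annulus of radius $s$ about its pole. In the Green representation of $\psi^1$, the term $(a-\mathrm{Id})DU$ therefore contributes at most $C(n)C_0\delta$ on each dyadic annulus with $s\ge K_2\e$, by \eqref{DU}. The smaller annuli and the other terms contribute $O(1)$. So
\[|\psi^1|\le\eta\log(1/\e)+C .\]
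Let $\ell=\frac2{1+\eta}\log(1/\e)$. By Lemma~\ref{lem:gap} and \eqref{rough}, $\int(\log G+\ell)_+\le C$. Also $\int|U|\le C$ and $\mathcal L(\psi^0+\ell)=\ell(\dv b+d)$. The local maximum principle gives $\psi^0+\ell\le O(\eta)\log(1/\e)+C$ on $B^n_{1/4}$. This proves \eqref{GU}.

\emph{Step 2: one range of scales.} We claim that there is $C_1$, independent of $\theta\in(0,\frac12)$, such that
\begin{equation}\label{onestep}
\int_{B^n_s}e^{\beta(U_{\theta s}-U_s)}\lambda\le C_1\int_{B^n_{4s}}\lambda
\end{equation}
for concentric discs, provided $\tau+\e/s$ is small depending on $\theta$.

Dilate so that $s=1$, and put $\mathsf m=\int_{B^n_4}\lambda\le C$. Let $\omega\in C^1_c(B_3^n)$ equal $1$ on $B^n_2$, with $0\le\omega\le1$. Put
\[\Psi=\Gamma_{\theta,1}*(\omega^2\fh),\qquad\alpha=\beta/2<2,\qquad\phi=e^{\alpha\Psi}-1 .\]
Then $\Psi=U_\theta-U_1$ on $B^n_1$, $\spt\phi\subset B^n_4$, $\int|\Psi|\le C\mathsf m$ and $\|\phi\|_{C^1}\le C(\theta)\mathsf m$. Multiply the equation for $\Psi$ by $e^{2\alpha\Psi}-1=\phi^2+2\phi$. This gives
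\[\frac2\alpha\int|D\phi|^2=\int(\phi^2+2\phi)\,(k_\theta-k_1)*(\omega^2\fh).\]
Apply Proposition~\ref{prop:hardy} to $\omega$ times the translates of $\phi$. For any $\eta_1>0$,
\[\int\phi^2\,k_\theta*(\omega^2\fh)\le(1+\eta_1)\int|D\phi|^2+C\int\phi^2+o(1)C(\theta)\mathsf m^2 .\]
The term with $\phi^2$ and $k_1$ is at most $C\int\phi^2$. By Cauchy--Schwarz and \eqref{rough}, the terms linear in $\phi$ are at most $C\mathsf m^{1/2}\|D\phi\|_{L^2}$.

It remains to estimate $\int\phi^2$. On $\{\Psi\le A\}$ we have $\phi^2\le C_A|\Psi|$. The set $\{\Psi>A\}$ has measure at most $C/A$. By the Sobolev inequality, taking $A$ large makes $C\int\phi^2\le\eta_1\int|D\phi|^2+C'\mathsf m$.

Since $2/\alpha>1$, a small choice of $\eta_1$ now gives $\int|D\phi|^2\le C\mathsf m$, with $C$ independent of $\theta$. By \eqref{rough}, $\int_{B_1^n}e^{\beta\Psi}\lambda\le2\int_{B^n_1}(1+\phi^2)\lambda\le C_1\mathsf m$. This is \eqref{onestep}.

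\emph{Step 3: iteration.} By \eqref{DU}, $U_s$ has bounded oscillation on discs of radius $4s$. Summing \eqref{onestep} over a covering, we find that the integral of $e^{\beta U_{\theta s}}\lambda$ over a set is at most $C_2$ times the integral of $e^{\beta U_s}\lambda$ over its $5s$-neighbourhood. Here $C_2$ is independent of $\theta$. Choose $\theta$ with $C_2\le\theta^{-\eta}$. Iterate from $s=1/100$, where $U_s=0$, down to a fixed large multiple of $\e$, where $|U-U_s|\le C$. We get
\[\int_{\frac18B}e^{\beta U}\lambda\le C\e^{-\eta}\int_B\lambda .\]
Together with \eqref{GU} this proves \eqref{Gbeta}.
\end{proof}

Put $\bG=\sum_jG_j$, with $\bG=0$ if $m=1$. Let $s>1$ be fixed. Apply \eqref{Gbeta} with $\beta=\min\{s-1-\eta,4-\eta\}$, and use Lemma~\ref{lem:gap} and $G\le1$. This gives
\begin{equation}\label{Glocal}
\int_{\frac18B}\bG^s\le C\e^2\e_0^{2\min\{s,5\}-2-O(\eta)}\int_B\lambda .
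\end{equation}
The right side is linear in $\lambda$, so we can sum over a covering by discs $B$. By \eqref{rough},
\begin{equation}\label{Gglobal}
\int\bG^s\le C\e^{\min\{2s,10\}-O(\eta)}\ \text{ if }g=0,\qquad\int\bG^s\le C\e^{\min\{s+1,6\}-O(\eta)}\ \text{ in general}.
\end{equation}

\section{Proof of the regularity theorems}

\subsection{The gaps control the curvature}

Let $\ba(x')$ be $1$ plus the supremum of $|\nabla Y|$ over the part of $I$ above $B^n_\e(x')$.

\begin{lem}\label{lem:upper}
\emph{(a)} Given $\kappa'>0$ there is $c>0$ such that, for small $\tau$, $\bG(x')\le c$ implies $\bq(x')\le\kappa'$.

\noindent\emph{(b)} We have $\bq(x')\le C\bG(x')^{1-3\eta}+C\e^2\sup_{y'}e^{-c|x'-y'|/\e}\,\ba(y')^2$.
\end{lem}

\begin{proof}
(a) Suppose that $\tau\to0$ and $\bG(x')\to0$, and dilate by $1/\e$ about $(x',f_i(x'))$. The other sheets go to infinity. In a ball of radius $A\e$, the set $M^0$ agrees with the graph of $f_i$ up to area $CA^{n-2}\e^n$. By Propositions~\ref{prop:limit} and \ref{prop:tilt}, the limiting entire solution has a multiplicity $1$ hyperplane as its blow-down. By Wang's theorem \cite{Wang}, such a solution is a planar heteroclinic. So $q\to0$ locally uniformly.

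(b) Let $D$ be the smaller of $3\log(1/\e)$ and $\min_j(f_{j+1}-f_j)(x')/\e$. The claim is trivial if $D$ is bounded, so let $D$ be large. Take normal coordinates at $(x',f_i(x'))$ with last axis along $Y$, and dilate by $1/\e$. Consider
\[\Omega=\{|x_l|<10D\text{ for }l\le n,\ |y|<(1-\eta)D\}.\]
Since $\delta\ll\eta$, the other sheets are at distance at least $\eta D/2$ from $\Omega$. By (a), $\bq$ is as small as we wish there. So the sheet is a graph $y=f(x')$ with $|Df|+|D^2f|\le C(n)\delta$. With
\[\varphi=F-\partial_yv,\qquad\psi=(\partial_1v,\dots,\partial_nv),\]
we also have $|v-\Het(y-f)|+|\varphi|+|\psi|\le C(n)\delta$ on $\Omega$. Near the sheet this follows from the smallness of $q$, and away from it from \eqref{decay}.

Differentiate \eqref{veq} and use \eqref{Feq}. We have $F^2-|Dv|^2=\varphi(2F-\varphi)-|\psi|^2$ and $W''(v)+2\sqrt2F=1+v^2$. Hence, up to errors $O(\e^2(1+|x|^2))$,
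\[\Delta\psi=(W''(v)+O(\e))\psi,\qquad\Delta\varphi=\big(1+v^2-\sqrt2\varphi+O(\e)\big)\varphi-\sqrt2|\psi|^2 .\]
Outside $I$ we have $2W''(v)-\sqrt2>2.2$. So $\Phi=|\varphi|+|\psi|^2$ satisfies, weakly,
\[\Delta\Phi-(1+v^2-C(n)\delta)\Phi\ge-C|\psi|^21_I-C\e^2(1+|x|^2).\]
The function $b=\Het'^{\,\eta-1}$ satisfies $b''\le(1-\eta)(1+\Het^2)b$. Hence
\[\Psi_1=b(y-f(x'))+\sum_{l\le n}\cosh(x_l/2)\]
is a supersolution of the operator on the left, and $\Psi_1\ge c\,e^{\sqrt2(1-3\eta)D}$ on $\partial\Omega$. The function $\Psi_2=\sum_{l\le n+1}\cosh(x_l/4)$ satisfies $\Delta\Psi_2-\frac12\Psi_2\le-c\,e^{c|x|}$. By the maximum principle,
\[\Phi\le Ce^{-\sqrt2(1-3\eta)D}\Psi_1+C\Big(\e^2+\sup_{I\cap\Omega}e^{-c|x|}|\psi|^2\Big)\Psi_2 .\]
At the origin $\psi=0$. Integrating $\nabla Y$ along paths in $I$ bounds the supremum by the last term in (b). On a ball of fixed radius about the origin, $|w|+|Y-e_{n+1}|^2\le C\Phi+C\e^2$. Lemma~\ref{lem:point} completes the proof.
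\end{proof}

\begin{lem}\label{lem:Lp}
Let $s\ge2$, and let $\delta$ be small depending on $s$. Then for concentric discs,
\begin{align}
\int_{B^n_{r/2}}\Big(\ba^s+\sum_j|D^2f_j|^s\Big)&\le C\int_{B^n_r}(\bq/\e)^s+Cr^{n-s},\label{CZ}\\
\int_{B^n_{r/4}}\bq^s&\le C\int_{B^n_r}\bG^{(1-3\eta)s}+C\e^{2s}r^{n-2s}.\label{qG}
\end{align}
\end{lem}

\begin{proof}
Both bounds are trivial for $r\le C\e$. The functions $f_j^t$ solve equations whose leading coefficients are within $C(n)\delta$ of the identity. The Calder\'on--Zygmund estimate and Proposition~\ref{prop:sheets}(iii) bound $\int|D^2f^t_j|^s$ by the right side of \eqref{CZ}, for all $|t|\le6$. Near $\K$ we have $\ba\le C\bq/\e$. Away from $\K$ we have $|\nabla Y|\le C(|D^2f_j^t|+q/\e+1)$ on the graph of $f_j^t$. Integrating in $t$ and using the first bound in Lemma~\ref{lem:point} gives \eqref{CZ}.

Raise Lemma~\ref{lem:upper}(b) to the power $s$, integrate, and apply \eqref{CZ} with exponent $2s$. Points $y'$ at distance comparable to $r$ or more contribute at most $Cr^ne^{-cr/\e}$. Thus
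\[\int_{B^n_{r/4}}\bq^s\le C\int_{B^n_r}\bG^{(1-3\eta)s}+C\int_{B^n_r}\bq^{2s}+C\e^{2s}r^{n-2s}.\]
By Lemma~\ref{lem:upper}(a), $\bq^{2s}\le\kappa'\bq^s+C(\kappa')\bG^s$ for any given $\kappa'>0$. The resulting inequality holds on every subdisc. For small $\kappa'$, the absorption lemma \cite[Section 2.8]{Sim} gives \eqref{qG}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sheet}}

Take the sheets of Proposition~\ref{prop:sheets}, decreasing $\delta$ if necessary. Conclusion (i) follows from that proposition and \eqref{decay}. Conclusion (iii) follows from it and \eqref{rough}. The description of the zeros in (ii) holds because $|\zeta-z|\le C\e^2$ and $|\nabla(\zeta-z)|\le C\e$ on $I$, and because $u$ and $z$ have the same zeros if $g=0$. By \eqref{Abound}, Lemma~\ref{lem:Lp} and $\bq\ge\kappa$ on $\K$, conclusion (iv) and the bound on $\Hc^n(\K)$ follow from
\begin{equation}\label{goal}
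\int\bG^{(1-3\eta)p}\le C\e^p .
\end{equation}
In cases (b) and (c), this is \eqref{Gglobal} for $\eta$ small. Indeed $\min\{2p,10\}>p$ in case (b), and $\min\{p+1,6\}>p$ in case (c).

Now let $n\le9$. Take $r_0=\sqrt\e$ and $s=19/4$, so that $n/2<s<5$. Dilate a disc of radius $r_0$ to unit size. By \eqref{Glocal}, \eqref{rough} and \eqref{qG}, we have $\|\fh\|_{L^s}\le C\e_0^{-O(\eta)}$ on a smaller disc, for each pair of adjacent sheets. Since $2-n/s>\frac1{10}$, H\"older's inequality gives
\[|U-U_t|\le Ct^{1/10}\e_0^{-O(\eta)}.\]
By \eqref{hmorrey}, $|U_t|\le C(n)C_0\log(1/t)$. We can choose $t=\e_0^{O(\eta)}$ so that the first bound is $O(1)$. Since $C_0$ is independent of $\delta$, we get $U\le O(\eta)\log(1/\e_0)+C$. So \eqref{GU} gives the pointwise bound
\[\bG\le C\e_0^{2-O(\eta)}=C\e^{1-O(\eta)}.\]
Combine this with \eqref{Gglobal} for the exponent $\frac32$. We get $\int\bG^{(1-3\eta)p}\le C\e^{p+1-O(\eta)}$, which implies \eqref{goal}. Finally, Lemma~\ref{lem:upper}(a) gives $\bq<\kappa$ everywhere, so $\K=\emptyset$.\qed

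\subsection{Proof of Theorem~\ref{thm:main}}

If $\e$ is bounded below, the estimate follows from $\A_u\le C/\e$. Otherwise cover $E$ by small coordinate balls and dilate. By Lemma~\ref{lem:dens}, all further dilations to scales above $\e$ have energy at most some $\Lambda'$. So we may assume that $u\in\Sc(\tau,\Lambda')$, with $\tau$ as small as we wish depending on $\Lambda'$ and $p$. Put
\[\mathsf M(B_r(x))=r^{p-n}\e^{-1}\int_{B_r(x)\cap\{|u|\le0.9\}}\A_u^p .\]
Call a ball \emph{flat} if, after dilating it to $B_1$ and rotating, Theorem~\ref{thm:sheet} applies. Our hypotheses on $p$ imply those of that theorem, so $\mathsf M\le C$ on flat balls.

We claim that there are $\tau_1$ and $N_0$ with the following property. For every solution in $\Sc(\tau_1,\Lambda')$, the set $B_1\cap\{|u|\le0.9\}$ is covered by at most $N_0$ flat balls of radius at least $1/N_0$, together with balls of radii $r_i\le\frac1{10}$ such that $\sum r_i^{n-p}\le\frac12$.

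If not, take a sequence of counterexamples with $\tau_1\to0$ and $N_0\to\infty$. Let $V$ be its limit, as in Proposition~\ref{prop:limit}. The compact set $\operatorname{sing}V\cap\overline B_1$ is empty if $n\le6$. Otherwise $p<7$, and this set has zero $\Hc^{n-p}$ measure. Cover it by finitely many balls with $\sum r_i^{n-p}\le\frac12$. Cover the rest of $\spt\|V\|\cap\overline B_1$ by finitely many balls in which $V$ is smooth and very close to a hyperplane. By Hausdorff convergence these balls are flat for the late terms of the sequence. This is a contradiction, and the claim follows.

Let $\mathsf M_*<\infty$ be the supremum of $\mathsf M(B_r(x))$ over the balls with $B_{4r}(x)\subset B_3$. If $r\le\e/\tau_1$ then $\mathsf M\le C$. For larger $r$, the claim applied to the dilated solution gives $\mathsf M\le C+\frac12\mathsf M_*$. Hence $\mathsf M_*\le C$.\qed

\section{Proof of the compactness theorem}

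Along a subsequence the energy measures converge to $2\sigma\|V\|$, where $V$ is an integral varifold with locally bounded mean curvature \cite{HT,Ton2,BW2}. Pass to a further subsequence such that, on each ball of a countable base, the $u_k$ are either stable for all large $k$ or unstable for all large $k$. By the index bound, the set $\Sigma_0$ of points that lie in no stable ball is locally finite.

Outside $\Sigma_0$, each tangent cone of $V$ is the limit of an admissible sequence. By Proposition~\ref{prop:limit}, it is a hyperplane with multiplicity if it is invariant under translations along a subspace of dimension greater than $n-7$. Let $\Sigma$ consist of the points of $\spt\|V\|$ that lie in $\Sigma_0$ or have no planar tangent cone. The standard stratification by tangent cones gives the stated size of $\Sigma$.

Near any other point of $\spt\|V\|$, a suitable dilation of $u_k$ satisfies the hypotheses of Theorem~\ref{thm:sheet} for large $k$, by Lemma~\ref{lem:dens}. By conclusion (iv), the sheets subconverge weakly in $W^{2,p}$ and strongly in $W^{1,2}$. By (iii), the limits are Lipschitz weak solutions of the equation $H_j=g$, and hence are of class $C^{2}$.

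The argument for \eqref{diffuse} did not use $\tau_k\to0$. It shows that the energy measures have the same limit as $2\sigma\Hc^n$ restricted to $M^0$. The set $M^0$ agrees with the sheets up to area $O(\e_k^2)$. So $V$ is the sum of the limit graphs. In particular $\Sigma$ is closed.

If $n\le9$ then $\K=\emptyset$, so $\{u_k=0\}$ is a union of graphs. Their curvature is at most $C\ba$, which is bounded in $L^p$ for every finite $p$ by Lemma~\ref{lem:Lp} and \eqref{goal}. Sobolev embedding gives (ii).\qed

\end{document}
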